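\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{classtheorem}{Class Group Theorem}
\newtheorem*{selmertheorem}{Selmer Group Theorem}
\newtheorem*{symboltheorem}{Modular Symbol Theorem}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\XX}{\mathcal X}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\sm}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}

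\begin{document}

\title{The $2$-class groups of non-abelian fields in the cyclotomic $\Z_3$-extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a cubic field, a quartic field with a real place, a totally real abelian extension of a real quadratic field, or a totally real sextic field with Galois group $A_5$. We prove that the $2$-part of the class number is bounded in the cyclotomic $\Z_3$-extension of $K$. For this pair of primes, this extends Washington's theorem from abelian fields to totally real non-abelian fields, some of them non-solvable. The proof combines Serre's conjecture in characteristic two, Kato's Euler system, and a non-vanishing theorem for modular symbols.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ and $\ell$ be distinct primes, let $K$ be a number field, and let $h_n$ be the class number of the $n$th layer of the cyclotomic $\Z_p$-extension of $K$. If $K$ is abelian over $\Q$, then a theorem of Washington \cite{W2} asserts that
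\begin{equation}\label{washeq}
\sup_{n}\ \mathrm{val}_\ell(h_n)<\infty .
\end{equation}
The first cases were obtained in \cite{W1}, and Sinnott \cite{Si} found a second proof. Both proofs use the class number formula to reduce \eqref{washeq} to the non-vanishing modulo $\ell$ of generalized Bernoulli numbers. One expects \eqref{washeq} for every number field; it is the counterpart for $\ell\neq p$ of Iwasawa's conjecture that $\mu=0$. However, Bernoulli numbers see only the abelian part of a field, and we know of no earlier result that gives \eqref{washeq} for a totally real cubic field that is not Galois.

Here we prove \eqref{washeq} for $\ell=2$ and $p=3$ when $K$ is any cubic field or any quartic field with a real place. More generally, our Class Group Theorem applies to every totally real field whose permutation representation has constituents of dimension at most two in characteristic two. It is deduced from our Selmer Group Theorem, which concerns the twists of an arbitrary irreducible two-dimensional Galois representation in characteristic two. Precise statements appear in Section \ref{mainsec}.

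Both primes enter in an essential way. The Artin representations attached to a totally real field are even, so they do not come from holomorphic modular forms. Modulo $2$ the difference between even and odd disappears, and Serre's conjecture \cite{KW,Ki} provides a newform of weight two, and with it an Euler system \cite{Ka}. The role of the Bernoulli numbers is then played by modular symbols with denominator $p^n$. For $p=3$ the only roots of unity in $\Z_p$ are $\pm1$, and the required non-vanishing follows from relations among individual symbols. For $p\geq5$ one would have to control sums over the $(p-1)$st roots of unity, which we cannot do. Thus \eqref{washeq} remains open in general; even for $(\ell,p)=(2,3)$ we do not treat totally imaginary quartic fields with Galois group $S_4$.

An analogue of Washington's theorem for certain non-cyclotomic extensions of imaginary quadratic fields is due to Lamplugh \cite{La}. Modular symbols with prime power denominators, and their consequences for $L$-values modulo a prime, are studied by Kim and Sun \cite{KS} and in \cite{CD}. Our Modular Symbol Theorem is a result of the same kind, and we claim no novelty for the phenomenon; we prove it directly because we need characteristic two and arbitrary level and character. Its first step is the trace argument of Washington and Sinnott. Our use of the Euler system is the first step of Kolyvagin's method, for which see \cite{Ru}. Burungale and Tian \cite{BT} have developed that method for Kato's Euler system at the prime $2$, with applications to quadratic twists of elliptic curves.

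\section{Notation}\label{notationsec}

We fix embeddings of $\overline\Q$ in $\C$ and in $\overline\Q_2$, and let $\F$ be the residue field of $\overline\Q_2$. Put $G=\Gal(\overline\Q/\Q)$, and let $\sigma_b\in\Gal(\Q(\mu_m)/\Q)$ be the $b$th power map on $\mu_m$. Frobenius elements are arithmetic. Let $\Q_n$ be the layer of degree $3^n$ in the cyclotomic $\Z_3$-extension $\Q_\infty$ of $\Q$.

Let $\XX$ be the set of characters of finite order of $\Gal(\Q_\infty/\Q)$. We identify $\chi\in\XX$ with the even primitive Dirichlet character $b\mapsto\chi(\sigma_b)$. Since $\chi$ has odd order, we may also identify it with its reduction, which has values in $\F^\times$. \emph{Almost all} means all but finitely many. If $a\neq\pm1$ is an integer prime to $3$, then the order of $\chi(a)$ tends to infinity with the conductor of $\chi$. Similarly, a given open subgroup of $G$, or of a decomposition group at a finite prime, lies in the kernel of only finitely many $\chi\in\XX$.

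A \emph{representation} is a continuous representation of $G$ on a finite-dimensional discrete $\F$-vector space. By the previous remark, if $V$ is a representation and $v$ is a finite prime, then
\begin{equation}\label{hzeroeq}
H^0(\Q_v,V\otimes\chi)=0\qquad\text{for almost all }\chi\in\XX .
\end{equation}
The group of unramified classes in $H^1(\Q_v,V\otimes\chi)$ has the same dimension, so it vanishes as well. Let $S$ be a finite set of primes containing $2$, $3$ and the primes where $V$ is ramified, and let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. We define
$$
\Sel_S(V)=\ker\Big(H^1(G_S,V)\longrightarrow\bigoplus_{v\in S\cup\{\infty\}}H^1(\Q_v,V)\Big).
$$
For two such sets $S$ and $S'$, it follows from \eqref{hzeroeq} that $\Sel_S(V\otimes\chi)=\Sel_{S'}(V\otimes\chi)$ for almost all $\chi$.

Let $k$ be a field, $M$ a positive integer, and $\nu:(\Z/M\Z)^\times\to k^\times$ a character. A \emph{modular symbol} of level $M$ and character $\nu$ is a function $\Phi:\mathbb P^1(\Q)\times\mathbb P^1(\Q)\to k$ such that
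$$
\Phi(x,y)+\Phi(y,z)=\Phi(x,z),\qquad \Phi(\gamma x,\gamma y)=\nu(a)\Phi(x,y)\quad\text{for }\gamma=\sm abcd\in\Gamma_0(M).
$$
It is \emph{even} if $\Phi(-x,-y)=\Phi(x,y)$. For a prime $r$ we put
$$
(U_r\Phi)(x,y)=\sum_{b=0}^{r-1}\Phi\Big(\frac{x+b}r,\frac{y+b}r\Big),\qquad (V_r\Phi)(x,y)=\Phi(rx,ry),
$$
and if $r\equiv1\bmod M$ we put $T_r=U_r+V_r$. In the latter case the cusps $rx$ and $(x+b)/r$ are all equivalent to $x$ under $\Gamma_1(M)$. Finally, if $\chi\in\XX$ has conductor $3^n>1$, then we define
$$
\theta(\Phi,\chi)=\sum_{\substack{a\bmod 3^n\\ a\equiv1\bmod 3}}\chi(a)\,\Phi(\infty,a/3^n).
$$

\section{Main results}\label{mainsec}

We now state three theorems. Each of the first two is deduced from the one after it.

\begin{classtheorem}
Let $K$ be a number field, and let $P$ be the permutation representation of $G$ over $\F$ on the embeddings of $K$ in $\overline\Q$. Assume that every irreducible constituent of $P$ has dimension at most two. Assume also that either $K$ is totally real, or complex conjugation acts non-trivially on every two-dimensional constituent. Then there is an integer $n_0$ such that
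$$
\Cl(K\Q_{n_0})\otimes\Z_2\longrightarrow\Cl(K\Q_n)\otimes\Z_2
$$
is an isomorphism for all $n\geq n_0$. In particular, this holds if $K$ is
\begin{enumerate}
\item a cubic field, or a quartic field with a real place;
\item a totally real abelian extension of a real quadratic field;
\item a totally real sextic field whose Galois closure has group $A_5$.
\end{enumerate}
\end{classtheorem}

\noindent We prove this in Section \ref{classsec}.

Washington's theorem accounts for the one-dimensional constituents of $P$, and the next theorem accounts for the others. It has no hypothesis on ramification or on the action of complex conjugation.

\begin{selmertheorem}
Let $V$ be an irreducible representation of dimension two over $\F$, and let $S$ be a finite set of primes containing $2$, $3$ and the primes where $V$ is ramified. Then $\Sel_S(V\otimes\chi)=0$ for almost all $\chi\in\XX$.
\end{selmertheorem}

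\noindent We prove this in Section \ref{selmersec}, after the preparations of Section \ref{katosec}.

The last theorem is the non-vanishing statement on which the others rest.

\begin{symboltheorem}
Let $k\subset\F$ be a finite field, and let $\Phi$ be a non-zero even $k$-valued modular symbol of level $M$ and character $\nu$. Assume that
\begin{enumerate}
\item[(a)] $U_3\Phi$ is a linear combination of $\Phi$ and $V_3\Phi$;
\item[(b)] for every multiple $M'$ of $M$ there is an odd prime $r\equiv1\bmod M'$ such that $T_r\Phi$ is a non-zero multiple of $\Phi$.
\end{enumerate}
Then $\theta(\Phi,\chi)\neq0$ for almost all $\chi\in\XX$.
\end{symboltheorem}

\noindent Its proof occupies Sections \ref{symbolsec} and \ref{lemmasec}.

\section{Newforms and zeta elements}\label{katosec}

Fix an irreducible representation $V$ of dimension two. Our aim in this section is to construct a non-zero cohomology class for almost every twist of the dual $V^\vee$.

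\begin{lemma}\label{grouplemma}
Let $G'=\Gal(\overline\Q/\Q^{\mathrm{ab}})$. Then $V^{G'}=0$, some element of $G'$ has non-zero trace on $V$, and some element of $G$ acts on $V$ with order two.
\end{lemma}
\begin{proof}
The space $V^{G'}$ is a subrepresentation. It is not $V$, because the image of $G$ is not abelian. If every element of $G'$ had trace zero, then, having determinant one, every element of $G'$ would act unipotently. The image of $G'$ would be a $2$-group and would fix a non-zero vector. Finally, the irreducible representations over $\F$ of a group of odd order have odd dimension, so the image of $G$ has even order.
\end{proof}

\begin{lemma}\label{serrelemma}
There is a newform $f=\sum a_nq^n$ of weight two and level $M$, with $4\nmid M$, such that $a_r$ reduces to the trace of Frobenius on $V$ for almost all primes $r$.
\end{lemma}
\begin{proof}
In characteristic two the representation $V$ is odd. By Serre's conjecture \cite{KW,Ki} it arises from an eigenform of some weight $j+2\geq2$ on $\Gamma_1(N)$ with $N$ odd, and we may take $N\geq5$. We lower the weight as in \cite{AS}. The system of eigenvalues away from $2N$ occurs in $H^1(\Gamma_1(N),\mathrm{Sym}^j\F^2)$, and hence in $H^1(\Gamma_1(N),Y)$ for an irreducible $\F[\GL_2(\Z/2\Z)]$-module $Y$. Both irreducible modules are direct summands of the permutation module on $\mathbb P^1(\Z/2\Z)$. By Shapiro's lemma the system occurs in $H^1(\Gamma_1(N)\cap\Gamma_0(2),\F)$. The group $\Gamma_1(N)\cap\Gamma_0(2)=\Gamma_1(2N)$ is free, so the system lifts to characteristic zero by the lemma of Deligne and Serre. The lift is cuspidal because $V$ is irreducible.
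\end{proof}

Fix such an $f$. Let $\varepsilon$ be its character, with $\varepsilon(r)=0$ for $r\mid M$, and let $f^*=\sum\bar a_nq^n$. Let $F$ be the field generated by the $a_n$, let $\OO_0$ be the valuation ring of $F$ defined by our embedding in $\overline\Q_2$, and let $\OO$ be its completion, with uniformizer $\varpi\in\OO_0$. Put $X=X_1(M)$, with the model over $\Q$ used in \cite{Ka}, and let $J$ be its Jacobian.

Let $U\subset H^1(X(\C),\OO_0)$ be the submodule on which the Hecke operators act by the $a_n$. It is free of rank two. Then
$$
T=(U\otimes\OO)(1)\subset T_2J\otimes\OO
$$
is stable under $G$. For $r\nmid2M$, a Frobenius element at $r$ has trace $\bar a_r$ and determinant $\bar\varepsilon(r)r$ on $T$, so that $T\otimes\F\cong V^\vee$.

Let $\iota$ be the involution of $H^1(X(\C),\C)$ induced by $z\mapsto-\bar z$, and write $x^\pm=\frac12(1\pm\iota)x$. Let $\delta$ generate the submodule of $U$ fixed by $\iota$. If $\per(f)$ denotes the class of $2\pi if(z)\,dz$, then $\per(f)^+=\Omega\delta$ for some $\Omega\in\C^\times$. We define
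$$
\Phi_f(x,y)=\frac{\pi i}{\Omega}\Big(\int_x^yf(z)\,dz+\int_{-x}^{-y}f(z)\,dz\Big).
$$
This is an even modular symbol of level $M$ and character $\bar\varepsilon$, and $U_r\Phi_f+\varepsilon(r)V_r\Phi_f=a_r\Phi_f$ for every prime $r$. For $\chi\in\XX$ non-trivial, with Gauss sum $\tau(\chi)$, Birch's formula reads
\begin{equation}\label{bircheq}
\tau(\chi)L(f,\bar\chi,1)=2\Omega\,\theta(\Phi_f,\chi).
\end{equation}

\begin{lemma}\label{unitlemma}
The number $\theta(\Phi_f,\chi)$ is a $2$-adic unit for almost all $\chi\in\XX$.
\end{lemma}
\begin{proof}
Let $M'$ be a multiple of $M$. By Lemma \ref{grouplemma} and the Chebotarev theorem there is an odd prime $r\equiv1\bmod M'$ such that $a_r$, and hence $a_r-r-1$, is a unit. The number $(a_r-r-1)\Phi_f(x,y)$ is the value of $\delta$ on an element of $H_1(X(\C),\Z)$. Hence $\Phi_f$ takes values in $\OO_0$. Its reduction is non-zero, because $\Phi_f$ agrees with $\delta$ on closed paths and $\delta$ is not divisible by $\varpi$. The Modular Symbol Theorem applies to this reduction.
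\end{proof}

Next we recall Kato's Euler system. Let $\Sigma$ be the set of primes dividing $6M$, and fix an integer $c>1$ with $c\equiv1\bmod 6M$. For $m$ prime to $c$ there are classes $z_m\in H^1(\Q(\mu_m),T)$, unramified outside $\Sigma$, with the following properties.
\begin{enumerate}
\item[(K1)] If $m\mid m'$, then the corestriction of $z_{m'}$ to $\Q(\mu_m)$ is $(\prod_rE_r)z_m$, where $r$ runs over the primes dividing $m'$ and not $6Mm$, and
$$
E_r=1-\bar a_rr^{-1}\sigma_r^{-1}+\bar\varepsilon(r)r^{-1}\sigma_r^{-2}.
$$
\item[(K2)] The dual exponential $x_m=\exp^*(z_m)$ at $2$ lies in $S(f)\otimes_\Q\Q(\mu_m)$, where $S(f)$ is the $f$-part of $H^0(X,\Omega^1)\otimes F$. For every character $\chi$ modulo $m$, with $\pm=\chi(-1)$,
$$
\sum_{b\in(\Z/m\Z)^\times}\chi(b)\,\per(\sigma_bx_m)^\pm=C(\chi)\,L_{(6Mm)}(f^*,\chi,1)\,\delta^\pm .
$$
Here the Euler factors at the primes dividing $6Mm$ are omitted, and $C(\chi)$ is a product of two factors of the form $c^2-c\chi(c)^{\pm1}$.
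\end{enumerate}
Indeed, for $\xi\in\SL_2(\Z)$ the classes of \cite[(8.1.3)]{Ka}, with $d=c$, have these properties with $\delta$ replaced by the element $\delta(f,1,\xi)$ defined by the path $\xi(0,\infty)$; see Proposition 8.12 and Theorems 9.7 and 6.6 of \cite{Ka}. These results hold for every prime, including $2$. The classes have coefficients in the Tate twist of a lattice in $U\otimes F$ that is generated by the $\delta(f,1,\xi)$. Since $V$ is irreducible, any two Galois stable lattices are homothetic, so this lattice is $\varpi^{-j}U$ for some $j$. Write $\varpi^{-j}\delta$ as an $\OO_0$-linear combination of the $\delta(f,1,\xi)$. We take for $z_m$ the same combination of Kato's classes, multiplied by $\varpi^j$.

The following descent removes the factor $2$ in \eqref{bircheq}.

\begin{lemma}\label{descentlemma}
If $3\mid m$, then $z_m$ is the restriction of a unique class $z_m^+\in H^1(\Q(\mu_m)^+,T)$. The classes $z_m^+$ satisfy \textup{(K1)}.
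\end{lemma}
\begin{proof}
We have $\delta^-=0$ and $\per(f)^-\neq0$. By (K2), every $x_m$ is fixed by $\sigma_{-1}$. Thus, for $m$ odd, the classes $y_i=(1-\sigma_{-1})z_{2^im}$ form a norm compatible sequence with vanishing dual exponentials. Invert $2$, extend scalars, and decompose this sequence according to the characters of $\Gal(\Q(\mu_m)/\Q)$. Each component lies in the Iwasawa cohomology over $\Q(\mu_{2^\infty})$ of the representation attached to a twist of $f$. By \cite[Theorem 12.4(2)]{Ka} this module is free of rank one over the Iwasawa algebra with $2$ inverted. By \cite[Theorem 12.5(1)]{Ka} it contains an element whose dual exponentials are non-zero multiples of the central values of the twists of $2$-power conductor, and almost all of these values are non-zero \cite{Ro}. Hence a generator has non-zero dual exponential at almost all characters of finite order. It follows that each component of $(y_i)$ is zero, so that the $y_i$ are torsion.

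By Lemma \ref{grouplemma}, applied to $V^\vee$, the module $T/\varpi T$ has no invariants over an abelian field. Therefore $H^1(\Q(\mu_{2^im}),T)$ is torsion-free, and $y_i=0$. For the same reason, restriction identifies $H^1(\Q(\mu_m)^+,T)$ with the classes in $H^1(\Q(\mu_m),T)$ fixed by $\sigma_{-1}$, for any $m$ divisible by $3$. These identifications commute with corestriction, since $\Q(\mu_{m'})=\Q(\mu_{m'})^+\Q(\mu_m)$ for $m\mid m'$.
\end{proof}

Let $\chi\in\XX$ have conductor $3^n>1$. The ring $\OO_\chi=\OO[\chi]$ is unramified over $\OO$, and we write $T\otimes\chi$ for the twist of $T\otimes\OO_\chi$ by $\chi$. Twisting $z^+_{3^n}$ by $\chi$ and corestricting to $\Q$, we obtain
$$
z_\chi\in H^1(G_\Sigma,T\otimes\chi).
$$
Its restriction to $\Q(\mu_{3^n})$ is $\sum_b\chi(b)\sigma_bz_{3^n}$, where $b$ runs over $(\Z/3^n\Z)^\times/\{\pm1\}$.

Let $\KK=\Q_2(\mu_{3^nM})$. This field is unramified over $\Q_2$ because $4\nmid M$; let $\phi$ be its Frobenius automorphism. The cusp $\infty$ is rational over $\KK$, and $\omega_f=\sum a_nq^n\,dq/q$ is a basis of the $f$-part of $H^0(X_\KK,\Omega^1)\otimes_{\Z_2}\OO_\chi$ over $\KK\otimes_{\Z_2}\OO_\chi$. For $y\in H^1(\Q_2,T\otimes\chi)$ we define $x(y)\in\KK\otimes_{\Z_2}\OO_\chi$ by $\exp^*(y|_\KK)=x(y)\,\omega_f$.

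\begin{lemma}\label{locallemma}
For almost all $\chi\in\XX$, we have $2x(y)\in\OO_\KK\otimes\OO_\chi$ for all $y\in H^1(\Q_2,T\otimes\chi)$.
\end{lemma}
\begin{proof}
Write $x=x(y)$. The automorphism $\phi$ multiplies $\omega_f$ by a non-zero value of $\varepsilon$. Since $y$ is defined over $\Q_2$, we get $\phi(x)=\alpha x$, where $\alpha$ is $\chi(2)^{-1}$ times a non-zero value of $\varepsilon$. For almost all $\chi$ the element $1+a_2\alpha^{-1}$ is a unit, and we assume this.

The Tate curve defines a morphism from $\mathrm{Spec}\,\OO_\KK[[q]]$ to the smooth locus of the standard integral model of $X_\KK$. Composing with the Abel--Jacobi map based at $\infty$ gives a morphism to the N\'eron model of $J_\KK$ that sends $q=0$ to the origin. For $u\in\OO_\KK$, setting $q=2u$ therefore gives a point of the formal group of $J_\KK$, whose logarithm pairs with $\omega_f$ to
$$
\sum_{j\geq1}\frac{a_j(2u)^j}{j}\equiv2(u+a_2u^2)\pmod 4 .
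$$
The local Tate pairing of $y|_\KK\in H^1(\KK,T_2J\otimes\OO_\chi)$ with this point lies in $\OO_\chi$. By \cite[\S3]{BK} it is, up to sign, the trace $\Tr=\Tr_{\KK/\Q_2}\otimes1$ of $x$ times the above sum.

Suppose that $2x$ is not integral, and choose $i\geq1$ such that $x_0=2\varpi^ix$ is integral and non-zero modulo $\varpi$. Since $u^2\equiv\phi(u)\bmod2$, we find that
$$
0\equiv\Tr\big(x_0(u+a_2\phi(u))\big)=(1+a_2\alpha^{-1})\Tr(x_0u)\pmod\varpi
$$
for all $u\in\OO_\KK$. The trace form of $\OO_\KK$ is perfect, so $x_0\equiv0\bmod\varpi$. This is a contradiction.
\end{proof}

\begin{lemma}\label{indivisiblelemma}
For almost all $\chi\in\XX$, the image of $z_\chi$ in $H^1(G_\Sigma,(T\otimes\chi)/\varpi)$ is non-zero.
\end{lemma}
\begin{proof}
For almost all $\chi$, the series $L(f,\bar\chi,s)$ is the $L$-function of a newform, and the functional equation gives $L(f^*,\chi,1)=w(\chi)L(f,\bar\chi,1)$. The root number $w(\chi)$ is a $2$-adic unit. Indeed, its local factors at odd primes are local constants of integral $2$-adic representations, which are units \cite[\S6]{De}, and its factor at $2$ is a root of unity because $4\nmid M$.

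Let $x\in\overline\Q_2$ be the image of $x(z_\chi)$ under the multiplication map $\KK\otimes\OO_\chi\to\overline\Q_2$. By (K2) and \eqref{bircheq},
$$
x=\frac{C(\chi)L_{(6M)}(f^*,\chi,1)}{2\Omega}
=\frac{C(\chi)w(\chi)\theta(\Phi_f,\chi)}{\tau(\chi)}\prod_{\substack{r\in\Sigma\\ r\neq3}}\Big(1-\frac{\bar a_r\chi(r)}r+\frac{\bar\varepsilon(r)\chi(r)^2}r\Big).
$$
For almost all $\chi$, the number $C(\chi)$ and the Euler factors at odd primes are units. So are $\tau(\chi)$ and, by Lemma \ref{unitlemma}, $\theta(\Phi_f,\chi)$. Twice the Euler factor at $2$ is congruent to $\chi(2)(\bar\varepsilon(2)\chi(2)-\bar a_2)$ modulo $2$. If $M$ is odd, then $\varepsilon(2)$ is a root of unity, and if $M$ is even, then $\varepsilon(2)=0$ and $a_2$ is a root of unity. In both cases this expression is a unit for almost all $\chi$. Hence $2x$ is a unit. By Lemma \ref{locallemma}, $z_\chi$ is not divisible by $\varpi$ in $H^1(G_\Sigma,T\otimes\chi)$, which is the assertion.
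\end{proof}

\section{Proof of the Class Group Theorem}\label{classsec}

Let $S$ consist of $2$, $3$ and the primes ramified in $K$. We first restate Washington's theorem in cohomological terms. No condition at infinity is needed here.

\begin{lemma}\label{onedimlemma}
Let $\psi:G_S\to\F^\times$ be a character. For almost all $\chi\in\XX$, a class in $H^1(G_S,\psi\chi)$ that is locally trivial at every prime in $S$ is zero.
\end{lemma}
\begin{proof}
Let $A$ be the abelian field obtained by adjoining $\sqrt{-3}$ to the field cut out by $\psi$. Suppose that $\chi$ factors through $\Gal(\Q_n/\Q)$ and that $\psi\chi\neq1$. Then $H^1(\Gal(A\Q_n/\Q),\psi\chi)=0$. So a non-zero class as in the statement restricts to a non-zero element of $\Hom(\Cl(A\Q_n),\F)$, on which $\Gal(A\Q_n/\Q)$ acts by a character that determines $\chi$. Different $\chi$ give linearly independent elements. By \cite{W2}, the dimension of $\Hom(\Cl(A\Q_n),\F)$ is bounded independently of $n$.
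\end{proof}

\begin{proof}[Proof of the Class Group Theorem]
We claim that if $V$ is a quotient of $P$, then $\Sel_S(V\otimes\chi)=0$ for almost all $\chi$. We use induction on the length of $V$. Let $V'\subset V$ be irreducible, and put $V''=V/V'$. Let $s\in\Sel_S(V\otimes\chi)$. For almost all $\chi$ the image of $s$ in $H^1(G_S,V''\otimes\chi)$ is zero by induction, so $s$ comes from a class $s'\in H^1(G_S,V'\otimes\chi)$. By \eqref{hzeroeq} for $V''$, the class $s'$ is locally trivial at the primes in $S$.

If $V'$ has dimension one, then $s'=0$ by Lemma \ref{onedimlemma}. Suppose that $V'$ has dimension two. If $K$ is totally real, then $\Gal(\C/\R)$ acts trivially on $V\otimes\chi$, so $H^1(\R,V'\otimes\chi)$ injects in $H^1(\R,V\otimes\chi)$. Otherwise $V'\otimes\chi$ is free over $\F[\Gal(\C/\R)]$, so $H^1(\R,V'\otimes\chi)=0$. In both cases $s'\in\Sel_S(V'\otimes\chi)$, and $s'=0$ by the Selmer Group Theorem. This proves the claim.

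Put $K_n=K\Q_n$. The group $\Gal(K_n/K)$ has odd order, and each of its characters is the restriction of some $\chi\in\XX$. Thus $\Hom(\Cl(K_n),\F)$ is a direct sum of eigenspaces, and each eigenspace consists of restrictions of classes in some $H^1(K,\chi)$ that are unramified at all finite places and trivial at the infinite places. For almost all $\chi$ such classes are trivial at the places above $S$, as in Section \ref{notationsec}. By Shapiro's lemma they lie in $\Sel_S(P\otimes\chi)$, which is zero for almost all $\chi$. Hence there is an $n_0$ such that $\Gal(K_n/K_{n_0})$ acts trivially on $\Cl(K_n)/2\Cl(K_n)$ for all $n\geq n_0$. Having odd order, it acts trivially on $\Cl(K_n)\otimes\Z_2$. For the same reason, $\Cl(K_{n_0})\otimes\Z_2$ maps isomorphically onto the invariants. This proves the first assertion.

It remains to check the hypotheses for the listed fields. In case (1), an irreducible representation of the Galois group over $\F$ either has dimension one or is the faithful two-dimensional representation of a quotient $S_3$. If $K$ is not totally real, then complex conjugation is a transposition, and so is non-trivial in this quotient. In case (2), the Galois group of the Galois closure has an abelian subgroup of index two. In case (3), the Brauer character of $P$ takes the values $6,0,1,1$ on the classes of elements of order $1,3,5,5$. So its constituents are the trivial representation, twice, and the two representations of dimension two of $A_5\cong\SL_2(\F_4)$.
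\end{proof}

\section{Proof of the Selmer Group Theorem}\label{selmersec}

We keep the notation of Section \ref{katosec}. For $\chi\in\XX$ of conductor $3^n$, let $k=\OO_\chi/\varpi$, let $W=(T\otimes\chi)/\varpi$, and let $W^*=\Hom_k(W,k)$. As $k$ has characteristic two, $W^*$ is the Cartier dual of $W$, and $W^*\otimes\F\cong V\otimes\chi^{-1}$. Let $z\in H^1(G_\Sigma,W)$ be the reduction of $z_\chi$. We exclude finitely many $\chi$, so that $z\neq0$ by Lemma \ref{indivisiblelemma}, and so that some element of $G$ acts on $W$ as a scalar $\zeta\neq1$. We use the same letter for a class and a cocycle representing it.

\begin{lemma}\label{cheblemma}
Let $s\in H^1(G_\Sigma,W^*)$ be non-zero. There is a prime $r\nmid6Mc$ with a Frobenius element $\varphi$ that acts on $W$ with order two and satisfies
$$
z(\varphi)\notin(\varphi-1)W,\qquad s(\varphi)\notin(\varphi-1)W^*.
$$
\end{lemma}
\begin{proof}
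Since $\chi$ has odd order, Lemma \ref{grouplemma} gives an element $g$ acting on $W$ with order two. Let $H\subset G$ be the kernel of the action on $W$. The group $G/H$ contains the scalar $\zeta\neq1$, so $H^1(G/H,W)=0$, and $z|_H$ is a non-zero $G$-equivariant homomorphism. Its image spans $W$ over $k$ and is stable under $\zeta$. Hence the image of $z(H)$ in $W/(g-1)W$ is a non-zero subgroup stable under $\zeta$, and has at least four elements. As $z(hg)=z(h)+z(g)$, the $h\in H$ with $z(hg)\in(g-1)W$ form a set of measure at most $1/4$ in $H$. The same holds for $s$. Choose $h$ outside both sets, and apply the Chebotarev theorem to $hg$.
\end{proof}

\begin{lemma}\label{derivativelemma}
Let $r\nmid6Mc$ be a prime with a Frobenius element $\varphi$ that acts on $W$ with order two, and let $\rho$ generate the tame inertia group at $r$. There is a class $\kappa\in H^1(G_{\Sigma\cup\{r\}},W)$ such that $\kappa(\rho)=(\varphi-1)z(\varphi)$.
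\end{lemma}
\begin{proof}
Let $\Gamma$ be the Galois group of the cyclotomic $\Z_2$-extension of $\Q$, and let $\Lambda=k[[\Gamma]]$. This is an integral domain; let $I$ be its augmentation ideal. Write $[g]$ for the image of $g\in G$ in $\Gamma$, and let $g$ act on $\mathbf W=W\otimes_k\Lambda$ by $g\otimes[g]^{-1}$. Let $L=\Q(\sqrt r)$ if $r\equiv1\bmod4$, and $L=\Q(\sqrt{3r})$ otherwise, so that $L\subset\Q(\mu_{3r})^+$.

After twisting by $\chi$, reducing and corestricting, the sequences $(z^+_{2^i3^n})_i$ and $(z^+_{2^i3^nr})_i$ define, by Shapiro's lemma, classes $\mathbf z\in H^1(G_\Sigma,\mathbf W)$ and $\mathbf z_L\in H^1(L,\mathbf W)$. The reduction of $\mathbf z$ modulo $I$ is $z$. In this construction $\sigma_r^{-1}$ becomes $\chi(r)[\varphi]^{-1}$. Since $r=1$ in $k$, (K1) gives $\cor\,\mathbf z_L=\Delta\mathbf z$, where
$$
\Delta=\det(1-\varphi\mid\mathbf W)=(1-[\varphi]^{-1})^2 .
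$$
Note that $\Delta$ is a non-zero element of $I$.

Let $e:G\to\Z/2\Z$ be the character of $L$. The representation induced from $L$ by $\mathbf W$ is $\mathbf W[Y]/(Y^2)$, with $g$ acting by $(1+e(g)Y)g$, and corestriction corresponds to $Y\mapsto0$. Thus $\mathbf z_L$ is represented by a cocycle $\beta=\beta_0+Y\beta_1$ on $G_{\Sigma\cup\{r\}}$. After adding a coboundary we have $\beta_0=\Delta\mathbf z$ as cocycles. The cocycle relation gives
$$
\beta_1(gh)=\beta_1(g)+g\beta_1(h)+e(g)\,g\beta_0(h).
$$
Since $\Delta\in I$, the reduction $\kappa$ of $\beta_1$ modulo $I$ is a cocycle with values in $W$.

On the decomposition group at $r$, the cocycle $\beta$ factors through the tame quotient, in which $\varphi\rho=\rho^r\varphi$. The element $\rho$ acts by $1+Y$, and $\beta_0(\rho)=0$. Hence
$$
\beta(\varphi\rho)=\beta(\varphi)+Y\varphi\beta_1(\rho),\qquad
\beta(\rho^r\varphi)=Y\beta_1(\rho)+\beta(\varphi)+Y\beta_0(\varphi).
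$$
It follows that $(\varphi-1)\beta_1(\rho)=\Delta\mathbf z(\varphi)$. Applying the adjugate of $\varphi-1$ and cancelling $\Delta$, we get $\beta_1(\rho)=\mathrm{adj}(\varphi-1)\mathbf z(\varphi)$. On $W$ the endomorphism $\varphi-1$ has trace zero, so it is its own adjugate. Reduction modulo $I$ now gives the lemma.
\end{proof}

\begin{proof}[Proof of the Selmer Group Theorem]
It suffices to show that $\Sel_\Sigma(W^*)=0$ for the characters under consideration. Suppose that $s$ is a non-zero element. Let $r$ be given by Lemma \ref{cheblemma}, and $\kappa$ by Lemma \ref{derivativelemma}. By global reciprocity, the sum over all places $v$ of the local Tate pairings $\langle\kappa,s\rangle_v$ is zero. The terms with $v\in\Sigma\cup\{\infty\}$ vanish because $s$ is locally trivial there. The other terms with $v\neq r$ vanish because both classes are unramified. Hence $\langle\kappa,s\rangle_r=0$.

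At $r$, local duality gives a perfect pairing between
$$
H^1(\Q_r,W)/H^1_{\mathrm{ur}}(\Q_r,W)\cong W^{\varphi=1}\qquad\text{and}\qquad H^1_{\mathrm{ur}}(\Q_r,W^*)\cong W^*/(\varphi-1)W^*,
$$
and both spaces have dimension one over $k$. The class of $s$ in the second is non-zero. The class of $\kappa$ in the first is $(\varphi-1)z(\varphi)$, which is non-zero because the kernel of $\varphi-1$ on $W$ is $(\varphi-1)W$. Thus $\langle\kappa,s\rangle_r\neq0$, a contradiction.
\end{proof}

\section{Proof of the Modular Symbol Theorem}\label{symbolsec}

This section and the next are independent of Sections \ref{katosec}--\ref{selmersec}. We enlarge $k$ so that it contains the cube roots of unity, and let $3^m$ be the number of roots of unity of $3$-power order in $k$. Put $M'=3^{2m}M=3^eM_0$, with $3\nmid M_0$. For $n\geq e$, $a\in(\Z/3^n\Z)^\times$ and $\xi\in k$ with $\xi^{3^m}=1$, we put
$$
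A_n(a)=\Phi(\infty,a/3^n),\qquad H_n(a,\xi)=\sum_{b\bmod3^m}\xi^bA_n\big(a(1+3^{n-m}b)\big).
$$
Since $n\geq2m$, we have
\begin{equation}\label{shifteq}
H_n\big(a(1+3^{n-m}b),\xi\big)=\xi^{-b}H_n(a,\xi).
\end{equation}

A non-zero column vector $w={}^t(w_1,w_2)$ stands for the cusp $w_1/w_2$. An \emph{edge of depth $n$}, for $n\geq e$, is a pair $(w,x)$ of vectors in $\Z^2$ such that
$$
\det(w,x)=3^n,\qquad 3\nmid w_1x_1,\qquad M'\mid w_2 .
$$
Its \emph{ratio} is $a=x_1/w_1\in(\Z/3^n\Z)^\times$. These conditions imply that $3^e\mid x_2$ and that $w$ is primitive. If $\gamma\in\Gamma_0(M')$ has first column $w$, then $\gamma^{-1}x={}^t(a',3^n)$ with $a'\equiv a\bmod 3^n$. So for every modular symbol $\Psi$ of level $M'$ and character $\nu$,
\begin{equation}\label{edgeeq}
\Psi(w,x)=\nu(w_1)\Psi(\infty,a/3^n).
\end{equation}

For a primitive $3^m$th root of unity $\zeta$ we define the twist
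$$
\Phi_\zeta(x,y)=\sum_{b\bmod3^m}\zeta^b\,\Phi(x+b/3^m,y+b/3^m).
$$
Translation by $b/3^m$ takes an edge $(w,x)$ of depth $n$ to another edge of depth $n$. It does not change $w_1$ modulo $3^mM$, and it adds $3^{n-m}b/w_1^2$ to the ratio. Hence \eqref{edgeeq} gives
\begin{equation}\label{twisteq}
\Phi_\zeta(w,x)=\nu(w_1)H_n(a,\zeta^{w_1x_1}).
\end{equation}
We say that $n\geq e$ is \emph{null} for $\zeta$ if $\Phi_\zeta$ vanishes on all edges of depth $n$, and \emph{weakly null} if it vanishes on those with $w_1x_1\equiv1\bmod3^m$.

The idea of the proof is that vanishing at a single depth forces vanishing at many smaller depths. The argument uses three lemmas, which are stated after it and proved in Section \ref{lemmasec}.

\begin{proof}[Proof of the Modular Symbol Theorem]
Suppose that $\theta(\Phi,\chi)=0$ for infinitely many $\chi$. By Lemma \ref{tracelemma} there is a $\zeta$ for which infinitely many $n$ are weakly null. Let $\mathcal R$ be the set of integers $R\geq m$ such that $R\equiv-j\bmod d_j$ for $j=e$ or $j=e+1$, with $d_j$ as in Lemma \ref{hexagonlemma}. The greatest common divisor of $\mathcal R$ divides both $e$ and $e+1$, so every large integer is a sum of elements of $\mathcal R$. Given $h>2e+2$, choose a weakly null $n$ such that $n-h$ is such a sum. Repeated use of Lemma \ref{hexagonlemma} shows that $h$ is null.

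There are edges of depth $h$ with any given ratio $a$ and any given unit $w_1$ modulo $3^m$, and for these $w_1x_1\equiv aw_1^2\bmod 3^m$. By \eqref{twisteq}, $H_h(a,\zeta^i)=0$ whenever $i\equiv a\bmod3$. Since $\Phi$ is even, $H_h(-a,\xi)=H_h(a,\xi)$. So $H_h(a,\xi)=0$ for all $a$ and all primitive $3^m$th roots of unity $\xi$. Fourier inversion on $\Z/3^m\Z$ now gives
$$
A_h(a+3^{h-1})=A_h(a)\qquad\text{for all }h>2e+2\text{ and all }a\in(\Z/3^h\Z)^\times .
$$

Let $\Psi(x,y)=\Phi(x+1/3,y+1/3)-\Phi(x,y)$. Conjugation by $\sm1{1/3}01$ maps $\Gamma_0(9M)$ into $\Gamma_0(M)$ and preserves the upper left entry modulo $M$, so $\Psi$ is a modular symbol of level $M'$ and character $\nu$. Translation by $1/3$ commutes with $T_r$ for $r\equiv1\bmod M'$. By hypothesis (b) and Lemma \ref{generationlemma}, $\Psi=0$.

Thus $\Phi$ is invariant under translation by $1/3$, and therefore $(U_3\Phi)(x,y)=\Phi(x/3,y/3)$. If $\Phi$ is invariant under translation by $3^{-i}$, then by hypothesis (a) so is $U_3\Phi$, and hence $\Phi$ is invariant under translation by $3^{-i-1}$. By induction, $\Phi(\infty,a/3^n)=\Phi(\infty,0)$ for all $a$ and $n$. A second application of Lemma \ref{generationlemma} gives $\Phi=0$, contrary to our assumption.
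\end{proof}

\begin{lemma}\label{tracelemma}
Let $\chi\in\XX$ have conductor $3^n$ with $n\geq e$. If $\theta(\Phi,\chi)=0$, then $n$ is weakly null for $\zeta=\chi(1+3^{n-m})$.
\end{lemma}

The next lemma is the main step. It comes from a closed path made of two edges of depth $n-R$ and four edges of depth $n$.

\begin{lemma}\label{hexagonlemma}
For every $j\geq e$ there is a positive integer $d_j$ with the following property. If $n$ is weakly null for $\zeta$, and $R\geq m$ satisfies $R\equiv-j\bmod d_j$ and $n-R>2j$, then $n-R$ is null for $\zeta$.
\end{lemma}

\begin{lemma}\label{generationlemma}
Let $\Psi$ be a $k$-valued modular symbol of level $M'$ and character $\nu$. Assume that there is a $C\in k$ such that $\Psi(\infty,a/3^n)=C$ for all large $n$ and all $a$ prime to $3$. Assume also that $T_r\Psi=\lambda\Psi$ with $\lambda\neq0$ for some odd prime $r\equiv1\bmod M'$. Then $\Psi=0$.
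\end{lemma}

\section{Proofs of the lemmas on modular symbols}\label{lemmasec}

\begin{proof}[Proof of Lemma \ref{tracelemma}]
The character $\chi$ is injective on the classes modulo $3^n$ that are congruent to $1$ modulo $3$. Among these, it takes values in $k$ exactly on the classes $1+3^{n-m}b$, where its value is $\zeta^b$. A root of unity $\eta$ of order $3^i>3^m$ has minimal polynomial $X^{3^{i-m}}-\eta^{3^{i-m}}$ over $k$, and so has trace zero. The degree of $k(\chi)$ over $k$ is odd, so the trace is the identity on $k$. Therefore, for $a\equiv1\bmod3$,
$$
H_n(a,\zeta)=\Tr_{k(\chi)/k}\big(\chi(a)^{-1}\theta(\Phi,\chi)\big)=0 .
$$
An edge with $w_1x_1\equiv1\bmod3^m$ has ratio congruent to $1$ modulo $3$, so the lemma follows from \eqref{twisteq}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hexagonlemma}]
For each pair $(u,v)$ of units modulo $3^m$, fix positive integers $s$ and $N$ such that
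$$
M_0\mid N,\qquad su^2\equiv1\bmod3^m,\qquad Nsv^2\equiv1\bmod3^m,
$$
and put $D=1-9^jNs^2$. Choose $d_j$ such that $9^{d_j}\equiv1$ modulo each of these finitely many integers $D$.

Let $(w,x)$ be an edge of depth $h=n-R$, and let $s$, $N$ and $D$ be the integers attached to $(w_1,x_1)$ modulo $3^m$. Put
$$
t=9^js,\qquad s'=s\,(1-9^{R+j})/D .
$$
Then $s'$ is an integer, and $s'\equiv s\bmod9^j$. Define
$$
y=sw+3^Rx,\qquad w'=w-Nty,\qquad z=3^Rw+Ns'x,\qquad x'=x+tz .
$$
The four pairs $(w,y)$, $(w',y)$, $(z,x')$ and $(z,x)$ have determinant $3^n$. The second coordinates of $w'$ and $z$ are divisible by $M'$, because $M'$ divides $w_2$, $Nt$ and $Nx_2$. Modulo $3^m$ we have
$$
w_1'\equiv w_1,\qquad y_1\equiv sw_1,\qquad z_1\equiv Nsx_1,\qquad x_1'\equiv x_1 .
$$
So the four pairs are edges of depth $n$, and in each the product of the first coordinates is congruent to $1$ modulo $3^m$. By hypothesis $\Phi_\zeta$ vanishes on them. Following the path $w,y,w',x',z,x$, we obtain
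\begin{equation}\label{hexagoneq}
\Phi_\zeta(w,x)=\Phi_\zeta(w',x').
\end{equation}

Now $(w',x')=(w,x)g$, where
$$
g=\begin{bmatrix}D&3^Rt\\-3^RNt&1+Nts'\end{bmatrix}.
$$
We have
$$
\det g=D+Nts(1-9^{R+j})+9^RNt^2=D+Nts=1,
$$
and
$$
g\equiv1+9^jNs^2\begin{bmatrix}-1&\\&1\end{bmatrix}\pmod{3^{2j+1}}.
$$
Thus $(w',x')$ is again an edge of depth $h$. Its first coordinates agree with those of $(w,x)$ modulo $3^m$, and $w_1'\equiv w_1\bmod M$. We may therefore iterate \eqref{hexagoneq} with the same matrix $g$. For $i=h-1-2j\geq0$,
$$
g^{3^i}\equiv1+3^{h-1}Ns^2\begin{bmatrix}-1&\\&1\end{bmatrix}\pmod{3^h}.
$$
So if $(w,x)$ has ratio $a$, then $(w,x)g^{3^i}$ has ratio $a(1+2\cdot3^{h-1}Ns^2)$. By \eqref{twisteq} and \eqref{shifteq}, with $\xi=\zeta^{w_1x_1}$,
$$
\Phi_\zeta(w,x)=\Phi_\zeta\big((w,x)g^{3^i}\big)=\xi^{-2\cdot3^{m-1}Ns^2}\,\Phi_\zeta(w,x).
$$
Since $3\nmid Ns$, the factor on the right is a primitive cube root of unity. Hence $\Phi_\zeta(w,x)=0$.
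\end{proof}

\begin{proof}[Proof of Lemma \ref{generationlemma}]
For $\gamma\in\Gamma_1(M')$, the value $\psi(\gamma)=\Psi(x,\gamma x)$ does not depend on the cusp $x$. It defines a homomorphism $\psi:\Gamma_1(M')\to k$ that vanishes on unipotent elements. We first show that $\psi=0$.

We use a theorem of Vaserstein \cite{Va,Li}: the matrices $\sm1b01$ and $\sm10{M_0b}1$ with $b\in\Z[1/3]$ generate the group of elements of $\SL_2(\Z[1/3])$ that are congruent to $\sm1*01$ modulo $M_0$. Let $\gamma\in\Gamma_1(M')$, and write it as a product of these generators. The partial products are matrices $(w^i,x^i)$, for $0\leq i\leq l$, such that $w^0={}^t(1,0)$, $(w^l,x^l)=\gamma$, $w^i_2\in M_0\Z[1/3]$, and consecutive matrices have the same first column or the same second column. We multiply all of them, including $\gamma$, on the left by $\sm1b01$, where $b\in\Z$ is chosen so that no $w^i$ or $x^i$ has first coordinate zero. This changes neither $w^0$ nor $\psi(\gamma)$. Write $w^l={}^t(a,c)$, so that $a\equiv1$ and $c\equiv0$ modulo $M'$.

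Let $L$ be a large integer with $3^L\equiv1\bmod a$. Multiply the second coordinate of each $w^i$ and $x^i$ by $3^L$, and then scale each vector by the power of $3$ that makes its first coordinate an integer prime to $3$. Each pair $(w^i,x^i)$ becomes an edge of large depth, and by \eqref{edgeeq} we now have $\Psi(w^i,x^i)=\nu(w_1^i)C$. Since consecutive edges have a vector in common,
$$
\Psi(w^i,w^{i+1})=\big(\nu(w_1^i)-\nu(w_1^{i+1})\big)C .
$$
Summing over $i$ gives $\Psi(\infty,a/(3^Lc))=(1-\nu(a))C=0$. On the other hand, $a/(3^Lc)=\gamma'\gamma\infty$, where
$$
\gamma'=\begin{bmatrix}1&0\\c(3^L-1)/a&1\end{bmatrix}\in\Gamma_1(M').
$$
Hence $\psi(\gamma)=\psi(\gamma'\gamma)=0$.

It follows that $\Psi(x,y)$ depends only on the classes of $x$ and $y$ under $\Gamma_1(M')$. Since $r\equiv1\bmod M'$, this gives $T_r\Psi=(r+1)\Psi$, which is zero because $r$ is odd. As $\lambda\neq0$, we conclude that $\Psi=0$.
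\end{proof}

\end{document}
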